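\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true, linkcolor=red, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{con}[thm]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\convhull}{convhull}

\begin{document}

\title[Log del Pezzo surfaces]{Sharp bounds for log del Pezzo surfaces via rational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of growth of the Picard number, the Gorenstein index and the number of deformation families of $\frac1k$-log canonical del Pezzo surfaces. The method is to describe an arbitrary such surface by boundedly many rational polygons without interior lattice points and a remainder of linear size. It also gives the optimal exponents in two classical bounds for Picard numbers: $1$ instead of $7/2$ in a theorem of Nikulin, and $3$ instead of $5$ in a theorem of Alexeev and Mori.
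\end{abstract}

\maketitle

\section{Introduction}

A normal projective complex surface $X$ is called \emph{log del Pezzo}, if it is log terminal and $-K_X$ is ample. It is \emph{$\frac1k$-log canonical}, if all its discrepancies are at least $\frac1k-1$. Alexeev \cite{Ale94} proved that for fixed $k$ these surfaces form a bounded family. The toric ones correspond to certain $k$-rational polygons with exactly one interior lattice point. They were enumerated in \cite{HHS23} for $k\le 3$ and by Bohnert and Springer \cite{BS24} for $k\le 6$, where their number is already $2\,444\,400\,116$.

We determine how fast the classification grows with $k$, without assuming a torus action. Write $Y$ for the minimal resolution of $X$ and $\rho$ for the Picard number. The \emph{index} of $X$ is the least $\ell\ge1$ such that $\ell K_X$ is Cartier. Two surfaces belong to the same \emph{deformation family}, if their minimal resolutions, together with the exceptional divisors, are linked by a chain of smooth projective families of simple normal crossing pairs over irreducible bases. All constants in the symbols $O$ and $\Theta$ are absolute.

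\begin{thm}\label{thm:main}
For $k\in\Z_{\ge2}$, the $\frac1k$-log canonical del Pezzo surfaces satisfy the following. In each row, the toric surfaces already reach the stated order.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{rl|l}
\textup{(i)} & maximal value of $\rho(X)$ & $\Theta(k)$\\
\textup{(ii)} & maximal number of singular points & $\Theta(k)$\\
\textup{(iii)} & maximal value of $\rho(Y)$ & $\Theta(k^2)$\\
\textup{(iv)} & maximal index & $e^{\Theta(k\log k)}$\\
\textup{(v)} & number of deformation families & $e^{\Theta(k)}$
\end{tabular}
\end{center}
\end{thm}

The same method gives the optimal order under a stronger and under a weaker hypothesis.

\begin{thm}\label{thm:index}
The minimal resolution of a log del Pezzo surface of index $\ell$ satisfies $\rho(Y)\le 89\ell+171$. For every $\ell$ there is an example with $\rho(Y)>\ell$.
\end{thm}

\begin{thm}\label{thm:pairs}
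Let $Y$ be a smooth projective rational surface and $B$ a divisor with real coefficients in $[0,1-\frac1k]$ such that $-(K_Y+B)$ is nef. Then $\rho(Y)\le 3500\,k^3$. The exponent $3$ is optimal.
\end{thm}

The best earlier general bounds that we know of are the following. In the situation of Theorem~\ref{thm:pairs}, Alexeev and Mori \cite{AM04} proved $\rho(Y)\le128k^5$. This gives $O(k^5)$ in rows (i)--(iii) and $e^{O(k^5\log k)}$ in row (iv). For row (v), we are only aware of finiteness. In the situation of Theorem~\ref{thm:index}, Nikulin \cite{Nik90} proved $\rho(Y)=O(\ell^{7/2})$, and Dais and Nill \cite{DN08} obtained a quadratic bound for toric surfaces.

Sharp results are available for the anticanonical volume. Jiang \cite{Jia13} found the optimal upper bound for surfaces, and Bie \cite{Bie26} found the optimal order of the lower bound, using a comparison with toric surfaces. An upper bound of optimal order in every dimension is given in \cite{BDY26}.

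Like Alexeev, we map $Y$ to a Hirzebruch surface and follow the multiplicities of the horizontal part of the boundary. The main new step is that all but $O(k)$ of the blown up points lie in at most $160$ toric charts. Each chart is governed by a polygon $P$ of area $O(k^3)$ such that $\frac1kP$ has no interior lattice points. The separation into toric and non-toric blow-ups is modelled on \cite{GHK15}, although our surfaces need not have an anticanonical curve. The lower bounds use polygons inscribed in a parabola, an idea of Arnold \cite{Arn80}.

Section~\ref{sec:prereq} collects what we need about rulings and reduces the problem to twenty fibres. In Section~\ref{sec:polygons} we construct the polygons. The upper bounds for Picard numbers, singular points and the index follow in Section~\ref{sec:picard}, and the deformation families are counted in Section~\ref{sec:families}. Section~\ref{sec:toric} contains the examples giving all lower bounds.

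\section{Prerequisites on rational surfaces}\label{sec:prereq}

Curves are irreducible, $k$ is a positive integer, and $\Vol(P)$ denotes twice the euclidean area of a polygon $P$. We use two facts on polygons.
\begin{enumerate}[(P1)]
\item A rational polygon without interior lattice points has lattice width at most three \cite[Lemma 4.1]{BS24}.
\item Up to affine unimodular equivalence, there are $e^{O(V^{1/3})}$ lattice polygons with $\Vol(P)\le V$ \cite{BP92}.
\end{enumerate}

\subsection{Pairs}

\begin{defi}
A \emph{$k$-pair} is a pair $(Y,B)$ as in Theorem~\ref{thm:pairs}. We set $M:=-(K_Y+B)$. For a curve $C\subseteq Y$, we write $b(C)$ for its coefficient in $B$ and $a(C):=1-b(C)\in[\frac1k,1]$.
\end{defi}

\begin{lemma}\label{lem:curve}
Every curve $C$ on a $k$-pair satisfies $K_Y\cdot C\le 2k-2$. If $K_Y\cdot C\ge1$, then $b(C)\ge\frac13$. If $K_Y\cdot C\ge5$, then $b(C)>\frac23$.
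\end{lemma}

\begin{proof}
We have $K_Y\cdot C+b(C)C^2\le(K_Y+B)\cdot C\le0$ and $C^2\ge-2-K_Y\cdot C$. Hence $K_Y\cdot C\le 2b(C)/a(C)$.
\end{proof}

\begin{rem}\label{rem:ldp}
Let $\pi\colon Y\to X$ be the minimal resolution of a $\frac1k$-log canonical del Pezzo surface. It is well known that $Y$ is rational, so $K_Y+B=\pi^*K_X$ defines a $k$-pair. The word \emph{exceptional} always refers to $\pi$. The exceptional curves are smooth and rational with self-intersection at most $-2$, and they have simple normal crossings. Over each singular point they form a chain or a star with three arms \cite[Theorem 4.7]{KM98}.

We have $M^2>0$, and $M$ vanishes on the exceptional curves. Every other curve satisfies $a(C)=1$, $M\cdot C>0$ and $K_Y\cdot C<0$. In particular, a curve is exceptional if and only if $C^2\le-2$.
\end{rem}

\subsection{Rulings}

Let $(Y,B)$ be a $k$-pair. All our upper bounds are trivial for $\PP^2$, so we exclude this surface from now on. Then $Y$ has a \emph{ruling}, i.e.\ a morphism to $\PP^1$ with general fibre $F\cong\PP^1$. We fix one, and write $m(G)$ for the multiplicity of a vertical curve $G$ in its fibre. Since $K_Y\cdot F=-2$, the $(-1)$-curves of a singular fibre have total multiplicity at least two.

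A \emph{model} is a birational morphism $\sigma\colon Y\to\FF_n$ over $\PP^1$. By the last observation, we can find a model which keeps a prescribed component of multiplicity one in each fibre. The \emph{points} of $\sigma$ are the $\rho(Y)-2$ points that it blows up. We write $x<y$ if $y$ is infinitely near to $x$. The curve created by $x$ has a strict transform $E_x$ and a total transform $e_x$ on $Y$.

A point $x$ lies on one or on two components $G$ of its fibre. It is called \emph{free} in the first case and \emph{satellite} in the second. We have $m(E_x)=\sum_{G\ni x}m(G)$.

Split $B=B^h+B^v$ into its horizontal and vertical parts and set
\[
H:=M+B^h=-K_Y-B^v,\qquad \nu_x:=H\cdot e_x,\qquad \mu_x:=\sum_{y\ge x}m(E_y)\,H\cdot E_y .
\]
The divisor $H$ is nonnegative on vertical curves and $H\cdot F=2$. Thus $\mu_y\le\mu_x$ for $y\ge x$, and the values of $\mu$ at pairwise incomparable points of one fibre add up to at most $2$. Since the fibre contains $m(E_x)e_x$, we get
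\begin{equation}\label{eq:mass}
0\ \le\ m(E_x)\,\nu_x\ \le\ \mu_x\ \le\ 2 .
\end{equation}
Intersecting $-K_Y-B^v$ with $e_x$ gives
\begin{equation}\label{eq:nu}
\nu_x=1+b(E_x)-\sum_{G\ni x}b(G)=
\begin{cases}
a(G)+1-a(E_x), & x\in G\text{ free},\\
a(G)+a(G')-a(E_x), & x\in G\cap G'.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:sum}
For every model we have $\sum_x\nu_x\le4k+4$.
\end{lemma}

\begin{proof}
Write $\sigma_*B^v\equiv\theta F$ with $\theta\ge0$. From $K_Y=\sigma^*K_{\FF_n}+\sum e_x$ we obtain
\[
\sum_x\nu_x\ =\ H\cdot K_Y+(K_{\FF_n}+\theta F)\cdot K_{\FF_n}\ \le\ M\cdot K_Y+B^h\cdot K_Y+8 .
\]
Here $M\cdot K_Y=-M^2-M\cdot B\le0$. The coefficients of $B^h$ add up to at most $B\cdot F\le2$, so $B^h\cdot K_Y\le4k-4$ by Lemma~\ref{lem:curve}.
\end{proof}

\begin{defi}
A fibre is \emph{special}, if it has a component $G$ with $m(G)=1$ and $b(G)\ge\frac1{10}$.
\end{defi}

\begin{prop}\label{prop:special}
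There are at most $20$ special fibres. For every model, the other fibres together contain at most $5k+5$ points.
\end{prop}

\begin{proof}
Take a model which keeps a component as in the definition in every special fibre. Then there are at most $10\theta$ special fibres, with $\theta$ as above. Let $S\subseteq\FF_n$ be a section with $S^2=-n$. Since $\sigma_*M$ is nef,
\[
0\ \le\ \sigma_*M\cdot S\ \le\ (2-n)-\theta+n\,b(S)\ \le\ 2-\theta .
\]
This proves the first claim.

Now take any model and a fibre that is not special. We show by induction along the blow-ups that its components satisfy $m(G)\le2$ and $b(G)<m(G)/10$. For multiplicity one this holds by assumption. Let $x$ be a point such that the claim holds for the components through $x$, and set $m:=m(E_x)\le4$. By \eqref{eq:mass} and \eqref{eq:nu},
\[
\frac2m\ \ge\ \nu_x\ >\ 1-\frac m{10}+b(E_x).
\]
This excludes $m=3,4$ and gives $b(E_x)<\frac2{10}$ for $m=2$, which completes the induction. It also shows $\nu_x>\frac45$, so the second claim follows from Lemma~\ref{lem:sum}.
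\end{proof}

\section{The polygons of a singular fibre}\label{sec:polygons}

In this section we fix a $k$-pair, a ruling, a model and one singular fibre. We show that at most $2k$ points of the fibre lie outside of eight toric charts.

Let $x$ be a free point on the component $G$ and set $\beta_x:=\mu_x/m(G)$. The points $y\ge x$ that lie on $G$ form a sequence $x=y_1<\dots<y_s$, where $y_{j+1}$ is the intersection of $G$ and $E_{y_j}$. We call it the \emph{branch} of $x$. Near $x$ the fibre equals $m(G)G$, so its part over $x$ is $m(G)(e_{y_1}+\dots+e_{y_s})$. Together with \eqref{eq:nu}, this gives
\begin{equation}\label{eq:branch}
\beta_x=\nu_{y_1}+\dots+\nu_{y_s},\qquad a(E_{y_j})=1+j\,a(G)-(\nu_{y_1}+\dots+\nu_{y_j}).
\end{equation}

\begin{defi}
A free point $x$ is \emph{light}, if $\beta_x\le\frac25$, and \emph{heavy} otherwise. The branch of a light point is a \emph{light branch}, and its \emph{weight} is $m(G)s$.
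\end{defi}

\begin{lemma}\label{lem:light}
If $x$ is light, then every point $y\ge x$ belongs to the branch of $x$. The weights of the light branches of a fibre add up to at most $2k$.
\end{lemma}

\begin{proof}
By \eqref{eq:branch}, we have $a(E_{y_j})>\frac35$ for all $j$. Suppose that $z>x$ is minimal outside the branch. If $z$ is a free point on some $E_{y_j}$, then $\nu_z>\frac35$ by \eqref{eq:nu}. Otherwise $z$ is the intersection of $E_{y_{j-1}}$ and $E_{y_j}$ for some $j\ge2$. Then $\nu_z>\frac15$ and $m(E_z)\ge3m(G)$. In both cases \eqref{eq:mass} gives $\mu_z>\frac35m(G)>\mu_x$, a contradiction.

It follows that the light points are pairwise incomparable, so their values $\mu_x$ add up to at most $2$. Moreover, $a(E_{y_s})\le1$ and \eqref{eq:branch} give $\beta_x\ge s/k$. Hence $m(G)s\le k\mu_x$.
\end{proof}

Whenever $x$ is heavy and there are heavy points on $E_x$, we choose one of them as the successor of $x$. This divides the heavy points into maximal sequences $x_1<\dots<x_r$ of successors, which we call \emph{strings}.

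\begin{lemma}\label{lem:strings}
A fibre contains at most eight strings. Each string satisfies $r<1+\nu_{x_1}+\dots+\nu_{x_r}$. In particular, $r\le4k+4$.
\end{lemma}

\begin{proof}
Let $x<x'$ be heavy with $m(E_x)=m(E_{x'})$. Then all points between them are free. They are heavy as well, since $\mu$ is monotone. Thus $x$ has a successor. Consequently, the last points of the strings with a given multiplicity $m$ are pairwise incomparable. Each has $\mu>\frac25m$, so there are fewer than $5/m$ of them. In total we get at most $4+2+1+1$ strings.

If $x_1$ lies on $G_0$, then \eqref{eq:nu} gives $\sum_j\nu_{x_j}=r+a(G_0)-a(E_{x_r})>r-1$. Now apply Lemma~\ref{lem:sum}.
\end{proof}

\begin{con}\label{con:chart}
Let $x_1<\dots<x_r$ be a string, with $x_1$ lying on $G_0$. Its \emph{chart} consists of all points $y$ such that the last free point $\le y$ belongs to the string. We assign vectors to the corresponding curves by
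\[
u(G_0):=(1,0),\qquad u(E_{x_j}):=(1,j),\qquad u(E_y):=u(G)+u(G'),
\]
where the last rule applies to a satellite point $y\in G\cap G'$. Together with $(0,1)$, these vectors generate a regular fan subdividing $\R^2_{\ge0}$. Let $\varphi$ be the function that is linear on each cone and satisfies $\varphi(u(G))=a(G)$ and $\varphi(0,1)=1$. The \emph{polygon of the chart} is
\[
P\ :=\ \{u\in\R^2_{\ge0}\mid\varphi(u)\le1\}.
\]
\end{con}

By Lemma~\ref{lem:light}, every point of the fibre belongs to exactly one chart or light branch.

\begin{prop}\label{prop:polygon}
The polygon $P$ of a chart has the following properties.
\begin{enumerate}[(i)]
\item $P$ is convex. If $x$ is a point of the chart with $a(E_x)=1$ and $M\cdot E_x>0$, then $u(E_x)$ is a vertex of $P$.
\item $\frac1kP$ has no interior lattice points.
\item $\Vol(P)\le21k^3$. Moreover, $P\subseteq[0,21k^3]^2$, and the chart has at most $21k^3$ points.
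\end{enumerate}
\end{prop}

\begin{proof}
For (i), let $Y'$ be obtained from $\FF_n$ by blowing up only the points of the chart and the points below $x_1$. Let $\psi\colon Y\to Y'$ be the induced morphism. On $Y'$, the curves of the chart form a chain, ordered like the rays of the fan. Let $G\ne G_0$ be one of them, with $(\psi_*G)^2=-c$, and let $u^-,u^+$ be the generators adjacent to $u:=u(G)$. Then $u^-+u^+=cu$, since this relation is preserved by each blow-up.

Within its fibre, $\psi_*G$ meets only the curves belonging to $u^\pm$, where $(0,1)$ contributes no curve. Hence
\[
\varphi(u^-)+\varphi(u^+)-c\,\varphi(u)\ =\ (-K_{Y'}-\psi_*B^v)\cdot\psi_*G\ =\ H\cdot\psi^*\psi_*G .
\]
The right hand side is at least $H\cdot G\ge M\cdot G\ge0$. So $\varphi$ is convex, and it bends along the ray of $u$ if $M\cdot G>0$. This proves (i).

The fan is regular and $\varphi\ge\frac1k$ on its generators. Therefore $\varphi\ge\frac1k$ on $\Z^2_{\ge0}\setminus\{0\}$, which gives (ii).

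For (iii), consider the convex function $\alpha(\xi):=\varphi(1,\xi)$, so that $\Vol(P)=\int_0^\infty\alpha^{-2}\,d\xi$. The generator adjacent to $(1,0)$ is $(s,1)$, where $s$ is the length of the branch of $x_1$. By \eqref{eq:branch}, the slope of $\alpha$ at zero is $1-\beta_{x_1}\ge-1$. For $\xi\ge r$, we have $\alpha(\xi)=a(E_{x_r})+\xi-r$. Thus $\alpha$ is $1$-Lipschitz and $\int_r^\infty\alpha^{-2}\,d\xi\le k$.

Given $\xi\ge0$, Dirichlet's approximation theorem provides integers $1\le p\le2k$ and $q\ge0$ with $|p\xi-q|\le\frac1{2k}$. Then
\[
\tfrac1k\ \le\ \varphi(p,q)\ =\ p\,\alpha(q/p)\ \le\ 2k\,\alpha(\xi)+\tfrac1{2k},
\]
so $\alpha\ge\frac1{4k^2}$ everywhere. Next, let $0<t\le\frac1k$ and $p:=\lfloor\frac1{kt}\rfloor$. Then $\alpha(q/p)\ge\frac1{kp}\ge t$ for all $q\in\Z_{\ge0}$. Hence the interval $\{\alpha<t\}$ has length at most $\frac1p\le2kt$. We conclude that
\[
\int_0^r\frac{d\xi}{\alpha^2}
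=\int_0^\infty\bigl|\{\xi\in[0,r]\mid\alpha(\xi)<t\}\bigr|\,\frac{2\,dt}{t^3}
\le\int_{1/(4k^2)}^{1/k}\frac{4k\,dt}{t^2}+rk^2\le20k^3,
\]
using $r\le4k+4$. So $\Vol(P)\le21k^3$.

Since $P$ contains $0$, $(1,0)$ and $(0,1)$, the coordinates of its points are at most $\Vol(P)$. Finally, every two-dimensional cone of the fan contributes a unimodular triangle to $P$, which bounds the number of points of the chart.
\end{proof}

\section{Picard numbers, singular points and the index}\label{sec:picard}

We now prove all upper bounds except the one for the number of families.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:pairs}]
By Proposition~\ref{prop:special}, Lemmas~\ref{lem:light} and~\ref{lem:strings} and Proposition~\ref{prop:polygon}, we have
\[
\rho(Y)\ \le\ 2+(5k+5)+20\,(2k+8\cdot21k^3)\ \le\ 3500\,k^3.\qedhere
\]
\end{proof}

From now on, $(Y,B)$ is the $k$-pair of a $\frac1k$-log canonical del Pezzo surface $X$. By Remark~\ref{rem:ldp}, the curve $E_x$ is exceptional unless the point $x$ is maximal. If $x$ is maximal, then $a(E_x)=1$ and $M\cdot E_x>0$.

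\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:index}]
The divisors $\ell B$ and $\ell M$ are integral. So we may take $k=\ell$, and $M\cdot E_x\ge\frac1\ell$ for every maximal point $x$. Since $M\cdot F\le2$, the multiplicities $m(E_x)$ of the maximal points of one fibre add up to at most $2\ell$. Each satellite blow-up increases the multiplicity, so there are fewer than $m(E_x)$ satellite points $y\le x$. Thus a fibre has at most $2\ell$ satellite points. By Lemma~\ref{lem:light}, it has at most $2\ell$ light points.

The special fibres contain at most $160$ strings. By Lemmas~\ref{lem:strings} and~\ref{lem:sum}, these consist of at most $160+4\ell+4$ points in total. Hence
\[
\rho(Y)\ \le\ 2+(5\ell+5)+20\cdot4\ell+(4\ell+164)\ =\ 89\ell+171 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:rho}
We have $\rho(X)\le1005k+7$ and $\rho(Y)\le10^4k^2$, and $X$ has at most $3015k+16$ singular points.
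\end{prop}

\begin{proof}
Let $t$ be the number of maximal points of a model. The polygon of a chart has lattice width at most $3k$, by (P1) and Proposition~\ref{prop:polygon}(ii). So its lattice points lie on $3k+1$ parallel lines, and at most $6k+2$ of them are vertices. Two of these are $0$ and $(0,1)$. By Proposition~\ref{prop:polygon}(i), the chart contains at most $6k$ maximal points. Therefore
\[
t\ \le\ 5k+5+20\,(2k+8\cdot6k)\ =\ 1005k+5 .
\]
If $g$ denotes the number of exceptional curves that are not of the form $E_x$, then $\rho(X)=t+2-g$. This gives the first bound, and also $g\le t+1$.

Consider the union of the curves $E_x$ with $x$ not maximal. Each of its connected components meets some $E_y$ with $y$ maximal, and such an $E_y$ meets at most two other components of its fibre. Hence $X$ has at most $2t+g\le3t+1$ singular points.

Let $E_1,\dots,E_r$ be the curves over one singular point, and let $\delta_j$ be the valence of $E_j$ in their graph. Expanding $(K_Y+B)\cdot\sum E_j=0$ with $E_j^2=-2-K_Y\cdot E_j$ gives
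\[
\sum_ja(E_j)\,K_Y\cdot E_j\ =\ \sum_jb(E_j)(2-\delta_j)\ \le\ 3 .
\]
As $K_Y\cdot E_j\ge0$, it follows that $\sum_jK_Y\cdot E_j\le3k$. Since $K_Y^2=M^2-K_Y\cdot B$, Noether's formula yields
\[
\rho(Y)\ =\ 10-M^2+K_Y\cdot B\ \le\ 10+3k(3t+1)\ \le\ 10^4k^2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:cartier}
For $k\ge2$, there is a positive integer $I\le e^{O(k\log k)}$ such that $IW$ is Cartier for every Weil divisor $W$ on $X$.
\end{prop}

\begin{proof}
The singularities of $X$ are rational. So the local class group of a singular point is annihilated by its \emph{determinant}, i.e.\ by $\det(-E_i\cdot E_j)$; see \cite{Lip69}. Since there are $O(k)$ singular points, it suffices to bound each determinant by $k^{O(1)}$.

A chain $E_1,\dots,E_r$ is described by a regular fan with generators $u_0,\dots,u_{r+1}$, and its determinant is $\Vol(\convhull(0,u_0,u_{r+1}))$. The linear function with values $a_0=a_{r+1}=1$ at $u_0$ and $u_{r+1}$ takes the value $a_j=a(E_j)$ at $u_j$. Cutting the triangle along the rays, we see that the determinant equals
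\[
\sum_{j=0}^r\frac1{a_ja_{j+1}}\ \le\ k^2\rho(Y).
\]
The same bound holds for each arm of a star. Indeed, contracting only the arm gives log discrepancies at least $a(E_j)$, by the negativity lemma. The central curve has self-intersection at least $-2k$ by Lemma~\ref{lem:curve}. The determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks. So a star has determinant at most $2k(k^2\rho(Y))^3$.
\end{proof}

\section{Deformation families}\label{sec:families}

We prove the upper bound in Theorem~\ref{thm:main}(v). We first count the possible singular fibres. Then we choose the ruling and the model so that the horizontal exceptional curves are under control.

The \emph{diagram} of a model is the isomorphism class of the following combinatorial data: the singular fibres, the points in each of them, and for every point the fibre components passing through it.

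\begin{prop}\label{prop:diagrams}
The models of minimal resolutions of $\frac1k$-log canonical del Pezzo surfaces have only $e^{O(k)}$ different diagrams. Each diagram has $O(k)$ singular fibres and $O(k)$ free points.
\end{prop}

\begin{proof}
The second statement follows from Proposition~\ref{prop:special} and Lemmas~\ref{lem:light} and~\ref{lem:strings}.

The singular fibres that are not special, together with their points, form a rooted forest with $O(k)$ vertices. Each point is either free or one of at most two nodes on the curve of its predecessor. This leaves $e^{O(k)}$ possibilities. It remains to obtain the same bound for a single special fibre. We record the following data.
\begin{enumerate}[(a)]
\item For each string, its length $r$ and the curve $G_0$ on which it starts. The latter is the component kept by $\sigma$, or it is given by a vector in an earlier chart.
\item For each chart, the set $V$ of vectors $u(E_x)$, where $x$ lies in the chart and is a maximal point of the model.
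\item The multiset of pairs $(G,s)$ describing the light branches, where $G$ is specified as in (a).
\end{enumerate}
These data determine the diagram. Indeed, every point of a chart is $\le y$ for some point $y$ of that chart whose vector occurs in (a), (b) or (c). The vector $u(E_y)$ determines the points of the chart below $y$ by the euclidean algorithm.

By Proposition~\ref{prop:polygon}(iii), the number of choices for (a) is polynomial in $k$. In (b), the set $V$ consists of vertices of $P$. Hence it has at most two elements, or it is the vertex set of a lattice polygon in $[0,21k^3]^2$ with $\Vol\le21k^3$. By (P2), there are $e^{O(k)}$ equivalence classes of such polygons. Each class has at most $(21k^3+1)^6$ members in the square, as an affine map is determined by the images of three vertices.

For (c), we count the possible pairs $(G,s)$ of a given weight $w$. If $G$ is given by the vector $(p,q)$ in a chart, then $m(G)=p\,m(G_0)$. So $p\le w$ and $q\le(4k+4)p$, and $s$ is determined by $G$. Thus there are at most $ckw^2$ such pairs, with an absolute constant $c$. The total weight is at most $2k$ by Lemma~\ref{lem:light}. Evaluating the generating function of the multisets at $\frac12$, we find that their number is at most
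\[
2^{2k}\prod_{w\ge1}(1-2^{-w})^{-ckw^2}\ =\ e^{O(k)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ruling}
$Y$ has a ruling with $(M\cdot F)^2\le162\,M^2$.
\end{lemma}

\begin{proof}
The divisor $K_Y+\tau M$ is nef for $\tau\gg0$, by the cone theorem and Remark~\ref{rem:ldp}. Run the $K_Y$-minimal model program with scaling of $M$. It ends with a morphism $Y\to Z$, where $Z$ is $\PP^2$ or $\FF_n$. Let $\tau>0$ be the last nef threshold, set $L:=\tau M$, and let $A$ be the pullback of a line or a fibre, respectively. For the points $x$ blown up by $Y\to Z$, put $\lambda_x:=L\cdot e_x$. The nef thresholds do not increase, so $0\le\lambda_x\le1$. Moreover,
\[
K_Y+L\ \equiv\ cA+\sum_x(1-\lambda_x)e_x,
\]
where $c\ge0$, and $c=0$ if $Z=\PP^2$. Set $\kappa:=-K_Y\cdot L=\tau M^2>0$. Intersecting with $L$ and with $K_Y$ gives
\begin{equation}\label{eq:L}
L^2=\kappa+2c+\sum_x\lambda_x(1-\lambda_x),\qquad \kappa=K_Z^2+2c-\sum_x\lambda_x .
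\end{equation}

We claim that $L^2\ge\frac1{18}$. Suppose not, and put
\[
J:=\{x\mid\lambda_x\ge\tfrac12\},\qquad \eta:=\sum_{x\in J}(1-\lambda_x)+\sum_{x\notin J}\lambda_x .
\]
By \eqref{eq:L}, we have $\bigl|K_Z^2-|J|\bigr|\le\kappa+2c+\eta\le2L^2<1$. Thus $|J|=K_Z^2$. As $L$ is nef, $J$ contains all points below its elements. So we can blow up $J$ alone, and we get a surface $Y'$ with $K_{Y'}^2=0$. The divisor $-K_{Y'}$ is the pushforward of $M+B$. Hence it is big, and therefore not nef.

Pick a curve $C\subseteq Y'$ with $K_{Y'}\cdot C\ge1$. Its strict transform on $Y$ has positive canonical degree too, so its coefficient in $B$ is at least $\frac13$. From $A\cdot B\le-K_Y\cdot A\le3$ we get $A\cdot C\le9$, and then $e_x\cdot C\le\max(1,A\cdot C)\le9$ for $x\in J$. Now the pushforward $L'$ of $L$ satisfies
\[
L'\cdot C\ \le\ -1+9(c+\eta)\ \le\ -1+18L^2\ <\ 0 .
\]
But $L'$ is nef. This proves the claim.

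If $Z=\FF_n$, take $F:=A$. If $Z=\PP^2$, take the ruling given by the lines through a blown up point. In both cases $(L\cdot F)^2\le9\le162L^2$.
\end{proof}

\begin{prop}\label{prop:horizontal}
Choose a ruling as in Lemma~\ref{lem:ruling} and let $D$ be the sum of the horizontal exceptional curves. Then $D\cdot F=O(1)$, and there is a model $\sigma\colon Y\to\FF_n$ for which one of the following holds.
\begin{enumerate}[(a)]
\item The number $n$ and the class of $\sigma_*D$ lie in a finite set independent of $X$ and $k$.
\item We have $n\le2k$, and $\sigma_*D$ is the negative section $S$, or the sum of $S$ and a section $S'$ with $S\cdot S'\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
The components of $D$ with self-intersection at most $-3$ have coefficient at least $\frac13$ in $B$. So their total degree over $\PP^1$ is at most $6$. The graph of the $(-2)$-curves is a forest, hence they split into two sets of pairwise disjoint curves. For one such set $\{C_j\}$, put $d_j:=C_j\cdot F$. The Hodge index theorem gives
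\[
\tfrac12\sum d_j^2\ =\ \Bigl(F+\tfrac12\sum d_jC_j\Bigr)^2\ \le\ \frac{(M\cdot F)^2}{M^2}\ \le\ 162 .
\]
Thus $D\cdot F=O(1)$. If $D=0$, then every model has $n\le1$, and (a) holds.

Otherwise let $C$ be a component of $D$ with $K_Y\cdot C$ minimal, and set $d:=C\cdot F$. Every singular fibre has a $(-1)$-curve whose intersection number with $C$ is at most $d/2$. Contracting such curves repeatedly, we get a model with $c_x:=C\cdot e_x\le d/2$ for all $x$. Put $C_0:=\sigma_*C$ and $K:=K_{\FF_n}$. Since $C_0+\frac d2K$ is numerically a multiple of $F$, we have $C_0^2+d\,K\cdot C_0=-2d^2$. With $C^2=-2-K_Y\cdot C$, this becomes
\begin{equation}\label{eq:mult}
\sum_xc_x(d-c_x)\ =\ (d-1)(2d+2+K_Y\cdot C).
\end{equation}
Note that $-K\cdot C_0$ equals $2-n$ if $C_0$ is the negative section, and is at least $n+2$ otherwise. So a bound on $|K\cdot C_0|$ leaves finitely many possibilities for $n$ and the class of $C_0$.

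Assume first that $K_Y\cdot C\le4$. Then \eqref{eq:mult} gives $\sum c_x=O(1)$, so $K\cdot C_0=K_Y\cdot C-\sum c_x$ is bounded. For any other component $C'$ of $D$, we have
\[
0\ \le\ C_0\cdot\sigma_*C'\ \le\ 1+(C'\cdot F)\sum_xc_x .
\]
The class of $\sigma_*C'$ is determined by its intersection numbers with $C_0$ and $F$. Hence (a) holds.

Now assume $K_Y\cdot C\ge5$. Then all components of $D$ have coefficient greater than $\frac23$ in $B$, so $D\cdot F\le2$. If $d=2$, then $D=C$ and all $c_x\le1$. So $C_0$ is a smooth rational curve, which forces $K\cdot C_0=-6$, and (a) holds. If $d=1$, then all $c_x$ vanish. So $C_0$ is the negative section and $n=-C^2\le2k$. A second component of $D$ is a section meeting $C$ at most once, and (b) holds.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}(v)]
Take a ruling and a model as in Proposition~\ref{prop:horizontal}, and set $d:=D\cdot F$. Add to $\sigma_*D$ all fibres that meet it in fewer than $d$ points. Let $Y_0\to\FF_n$ be an embedded resolution of this divisor, with reduced total transform $\Delta_0$.

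Call a family of simple normal crossing pairs \emph{labelled}, if its base is smooth and irreducible and the blown up points, the boundary components and the nodes are numbered globally. In case (a), the divisors $\sigma_*D$ lie in finitely many linear systems. By resolving over a geometric generic point, spreading out and applying noetherian induction, we can choose the pairs $(Y_0,\Delta_0)$ in $O(1)$ labelled families. In case (b), three labelled families suffice for each $n$, and at most one point is blown up. So we start with $O(k)$ labelled families, each having $O(1)$ blown up points and boundary components.

Now add the remaining singular fibres of $Y$ to the boundary, and blow up those points of $\sigma$ that have not been blown up in $Y_0$. We always include the new curve in the boundary. This is a sequence of steps of three kinds:
\begin{enumerate}[(1)]
\item add a smooth fibre and number its $d$ nodes,
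\item blow up a specified node,
\item blow up a point, other than a node, of a specified component.
\end{enumerate}
Given a labelled family, the results of a step (2) form a labelled family over the same base. The results of a step (3) form a labelled family over an open subset of the specified component. For a step (1), we pass to an open subset of the product of the base with $\PP^1$, and then to an \'etale cover of degree $d!$. This gives at most $d!$ labelled families. There are $O(k)$ steps of kind (1). So each starting family and each sequence of specified steps lead to $e^{O(k)}$ labelled families.

The sequence of steps can be read off from three pieces of data. The first is the diagram of $\sigma$, for which there are $e^{O(k)}$ choices. The second says which points and fibres of the diagram coincide with the $O(1)$ numbered ones of $(Y_0,\Delta_0)$. Here the number of choices is polynomial in $k$. The third says, for each of the $O(k)$ remaining free points, whether it lies on the horizontal boundary, and if so at which of the at most $d$ horizontal nodes of its fibre. This gives $(d+1)^{O(k)}$ choices. Satellite points need no further data, as they are nodes specified by the diagram.

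We end up with $e^{O(k)}$ labelled families. In each of them, we omit the blow-ups at the points that do not belong to $\sigma$, and we keep the boundary components which then have self-intersection at most $-2$. Intersection numbers and arithmetic genera are constant. So in every member these components are smooth rational curves, with the same graph as on $Y$. By Remark~\ref{rem:ldp}, we obtain $e^{O(k)}$ families of simple normal crossing pairs which contain every $Y$ together with its exceptional divisor.
\end{proof}

\section{LDP polygons on a parabola}\label{sec:toric}

It remains to prove the lower bounds. A lattice polygon $P$ is \emph{LDP}, if its vertices are primitive and $0\in P^\circ$. Its face fan defines a toric log del Pezzo surface $X_P$. The log discrepancy of the divisor given by a primitive vector $u$ is $\min\{t\ge0\mid u\in tP\}$. Thus $X_P$ is $\frac1k$-log canonical if and only if $P^\circ\cap k\Z^2=\{0\}$. The index of $X_P$ is the least common multiple of the lattice distances of the edges from the origin.

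\begin{con}
For $k\ge2$, set
\[
v_y:=(y^2-1,\,y),\qquad P_k:=\convhull(v_{-1},v_0,\dots,v_k).
\]
All $v_y$ are primitive and are vertices of $P_k$. The polygon lies in $\R\times[-1,k]$, and its slice at height $y$ is the interval $[y^2-1,(k-1)(y+1)]$. At height zero this is $[-1,k-1]$. Hence $P_k$ is LDP and $P_k^\circ\cap k\Z^2=\{0\}$. We also note that
\begin{equation}\label{eq:det}
\det(v_z,v_y)=(z-y)(yz+1).
\end{equation}
\end{con}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds were shown in Propositions~\ref{prop:rho} and~\ref{prop:cartier} and in Section~\ref{sec:families}.

The polygon $P_k$ has $k+2$ vertices, so $X:=X_{P_k}$ has Picard number $k$. For $1\le y\le k-1$, the cone spanned by $v_y$ and $v_{y+1}$ is resolved by the vectors $(j(y+1)-1,\,j)$ with $j=1,\dots,y$. They give a chain with self-intersections $-(y+2),-2,\dots,-2$. So $X$ has at least $k-1$ singular points and $\rho(Y)\ge k+\binom k2$. This settles (i)--(iii).

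The edge from $v_y$ to $v_{y+1}$ has lattice length one. By \eqref{eq:det}, its lattice distance from the origin is $f(y)=y^2+y+1$. Cilleruelo \cite{Cil11} proved that $\log\operatorname{lcm}(f(1),\dots,f(n))=n\log n+O(n)$ for each fixed irreducible quadratic $f\in\Z[y]$. This gives (iv).

For (v), let $J$ be a set of even integers between $2$ and $k-1$, and omit the vertices $v_y$ with $y\in J$. The resulting subpolygon of $P_k$ is still LDP. By \eqref{eq:det}, its cones have the determinants $2y^2$ for $y\in J$, one determinant $k^2-1$, and otherwise only odd determinants. So $J$ can be recovered from the determinants of the singular points, which are constant in a deformation family. We get at least $2^{\lfloor(k-1)/2\rfloor}$ families of singular toric surfaces.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:index} and~\ref{thm:pairs}]
The triangle with vertices $(0,-1)$, $(-1,\ell)$ and $(\ell+1,\ell)$ is LDP, and its edges have lattice distances $1$, $\ell$ and $1$ from the origin. Its surface has index $\ell$ and a singularity of type $A_\ell$. Hence $\rho(Y)>\ell$.

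For Theorem~\ref{thm:pairs}, let $Y$ be the toric surface whose rays are spanned by all primitive vectors in $P_k$. Two adjacent ones form a triangle with the origin that has no further lattice points, so $Y$ is smooth. Define $B$ by letting $K_Y+B$ be the pullback of the canonical divisor of $X_{P_k}$. Then $(Y,B)$ is a $k$-pair. The slice of $P_k$ at height $y\ge1$ has length $(y+1)(k-y)$. So it contains at least $(k-y)\phi(y)$ primitive vectors, where $\phi$ is Euler's function. Hence
\[
\rho(Y)+2\ \ge\ \sum_{y=1}^k(k-y)\phi(y)\ =\ \Theta(k^3).\qedhere
\]
\end{proof}

\begin{rem}
We have not determined the optimal constants. For example, blow up $2k$ general points on each of two disjoint lines in $\PP^1\times\PP^1$, and contract the strict transforms $S_0,S_\infty$ of these lines. Here $M=\frac1k(S_0+S_\infty)+2F$, where $F$ is a fibre of the other ruling. The result is a $\frac1k$-log canonical del Pezzo surface of Picard number $4k$. So the best asymptotic constant in Theorem~\ref{thm:main}(i) lies between $4$ and $1005$.
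\end{rem}

\begin{thebibliography}{99}

\bibitem{Ale94} V.~Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994), 779--810.

\bibitem{AM04} V.~Alexeev and S.~Mori, \emph{Bounding singular surfaces of general type}, in: Algebra, arithmetic and geometry with applications, Springer, Berlin, 2004, 143--174.

\bibitem{Arn80} V.~I.~Arnold, \emph{Statistics of integral convex polygons}, Funct. Anal. Appl. \textbf{14} (1980), 79--81.

\bibitem{BP92} I.~B\'ar\'any and J.~Pach, \emph{On the number of convex lattice polygons}, Combin. Probab. Comput. \textbf{1} (1992), 295--302.

\bibitem{Bie26} P.~Bie, \emph{Sharp quadratic bounds for anticanonical volumes of weak Fano surfaces}, arXiv:2609.06845.

\bibitem{BDY26} P.~Bie, P.~Du and Z.~Yu, \emph{Sharp polynomial upper bounds for anticanonical volumes}, arXiv:2610.10537.

\bibitem{BS24} M.~Bohnert and J.~Springer, \emph{Classifying rational polygons with small denominator and few interior lattice points}, arXiv preprint, October 2024.

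\bibitem{Cil11} J.~Cilleruelo, \emph{The least common multiple of a quadratic sequence}, Compos. Math. \textbf{147} (2011), 1129--1150.

\bibitem{DN08} D.~I.~Dais and B.~Nill, \emph{A boundedness result for toric log del Pezzo surfaces}, Arch. Math. \textbf{91} (2008), 526--535.

\bibitem{GHK15} M.~Gross, P.~Hacking and S.~Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015), 65--168.

\bibitem{HHS23} D.~H\"attig, J.~Hausen and J.~Springer, \emph{Classifying log del Pezzo surfaces with torus action}, arXiv:2302.03095.

\bibitem{Jia13} C.~Jiang, \emph{Bounding the volumes of singular weak log del Pezzo surfaces}, Internat. J. Math. \textbf{24} (2013), 1350110.

\bibitem{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.

\bibitem{Lip69} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{36} (1969), 195--279.

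\bibitem{Nik90} V.~V.~Nikulin, \emph{Del Pezzo surfaces with log-terminal singularities III}, Math. USSR-Izv. \textbf{35} (1990), 657--675.

\end{thebibliography}

\end{document}
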